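\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RS}{\widehat{\mathbb C}}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\wt}{\widetilde}

\title{Differences of distinct positive knots are not ribbon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 57K32, 20J05}
\keywords{Concordance, positive knots, ribbon knots, Kleinian groups}

\begin{document}

\begin{abstract}
We prove that two positive knots $K_0$ and $K_1$ are isotopic whenever $K_0\#-K_1$ is ribbon, or merely homotopy-ribbon. Hence the slice--ribbon conjecture implies that a smooth concordance class contains at most one positive knot. The fibered case is due to Baker. In place of the Casson--Gordon handlebody, our proof uses a Kleinian manifold built from the $\ell^2$-cohomology of the disk group.
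\end{abstract}

\maketitle

\section{Introduction}

All knots are oriented and lie in $S^3$, and $-K$ is the reversed mirror image of $K$. A knot is \emph{positive} if it has a diagram in which every crossing is positive. Two knots $K_0,K_1$ are \emph{smoothly concordant} if their difference $K_0\#-K_1$ is \emph{slice}, that is, bounds a smooth disk in $B^4$. A knot is \emph{ribbon} if it bounds such a disk without local maxima. It is \emph{homotopy-ribbon} if it bounds a locally flat disk whose exterior $W$ has $\pi_1\partial W\to\pi_1W$ surjective. Ribbon knots are homotopy-ribbon, and the slice--ribbon conjecture predicts that slice knots are ribbon.

\begin{theorem}\label{thm:main}
Let $K_0$ and $K_1$ be positive knots. If $K_0\#-K_1$ is homotopy-ribbon, then $K_0$ and $K_1$ are isotopic.
\end{theorem}

Connected sums of positive knots are positive, and prime decompositions are unique. This gives the following consequence.

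\begin{cor}\label{cor}
If the slice--ribbon conjecture holds, then every smooth concordance class contains at most one positive knot, and the prime positive knots are linearly independent in the smooth concordance group.
\end{cor}

To place these results, we look at three nested classes:
\[
\{\text{positive fibered knots}\}\subset\{\text{positive knots}\}\subset\{\text{strongly quasipositive knots}\}.
\]
For the first class, and indeed for all strongly quasipositive fibered knots, Baker \cite{Baker} proved that a ribbon difference forces isotopy. He built on work of Miyazaki \cite{Miy} and Casson--Gordon \cite{CG}; see Agol--Ren \cite{AR} for the recent state of the fibered theory. For the third class the statement fails. Tru\"ol \cite{Tr} found infinitely many strongly quasipositive knots concordant to any given non-trivial one, and her examples with companion $m(9_{46})$ have ribbon differences.

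For the middle class, Baader--Dehornoy--Liechti \cite{BDL} proved that each concordance class contains only finitely many positive knots. The conjecture that it contains at most one is implicit in work of Stoimenow \cite{Sto} and is stated by Boninger \cite{Bon}. Boninger showed that concordant positive knots with $|\sigma|\ge 2g-2$ have isomorphic rational Alexander modules. Following \cite{BG}, he also showed that a positive knot is minimal under ribbon concordance if the leading coefficient of its Alexander polynomial is a prime power. Theorem~\ref{thm:main} needs no assumption on signatures or Alexander polynomials.

We do not prove Stoimenow's conjecture unconditionally. The homotopy-ribbon hypothesis enters once, in Lemma~\ref{lem:disk}, and we do not know how to remove it.

\begin{question}
Does Theorem~\ref{thm:main} hold with ``topologically slice'' in place of ``homotopy-ribbon''?
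\end{question}

\begin{rem}
Our proof covers all knots bounding an iterated Murasugi sum of quasipositive fiber surfaces and Seifert surfaces of positive diagrams. In particular it contains Baker's theorem.
\end{rem}

\begin{rem}
The monodromy of a fibered homotopy-ribbon knot extends over a handlebody \cite{CG}. We have no monodromy. Instead we show that each closed-up Seifert surface bounds a canonical Kleinian manifold, its \emph{core}. We follow the core as the surface moves once around the knot, one Murasugi summand at a time. It sweeps out a smooth $4$-manifold with some unwanted Seifert fibered boundary components. Positivity lets us trade these for definite plumbings, and the slice--Bennequin inequality then shows that the core is taut.
\end{rem}

\textbf{Organization.} Section~\ref{sec:summands} cuts the exterior of a positive knot into pieces, and Section~\ref{sec:algebra} collects the algebra we need. Cores are constructed in Section~\ref{sec:cores} and moved across pieces in Section~\ref{sec:moving}. We prove that they are taut in Section~\ref{sec:taut} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:proof}.

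\section{Murasugi summands of positive knots}\label{sec:summands}

Seifert's algorithm turns a positive diagram into an iterated Murasugi sum of surfaces of positive special alternating diagrams \cite{Cr}. Such a surface $R$ is obtained from a plane bipartite graph $\mathcal G$ by replacing vertices with disks and edges with half-twisted bands. Its symmetrized Seifert form is definite \cite{Mu2}. After splitting at cut vertices, $\mathcal G$ is $2$-connected. Consider the condition
\begin{equation}\tag{$*$}
\text{the ends of an edge lie on no common face except the two faces containing that edge.}
\end{equation}
If $(*)$ fails at some edge, then $R$ is the plumbing along this edge of two smaller surfaces of the same kind. So every positive knot bounds an iterated Murasugi sum $F$ of surfaces of three types:
\begin{itemize}
\item quasipositive fiber surfaces (Hopf bands suffice);
\item unknotted annuli with $k\ge2$ full twists, for which $\mathcal G$ is a cycle of length $2k$;
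\item \emph{atoms}, for which $\mathcal G$ is $2$-connected, satisfies $(*)$ and is not a cycle.
\end{itemize}
Every iterated Murasugi sum of such surfaces is quasipositive \cite{Ru1,Ru2}.

A \emph{slab} is a sutured manifold with one suture whose bottom and top faces are connected and have the same genus. We write $A\cdot Z$ for $Z$ stacked on top of $A$, and $\bar Z$ for the mirror image of $Z$ in a face. Let $X$ be the exterior of $\partial F$. Just as for sums of fiber surfaces \cite{Ga}, $X$ cut along $F$ is a stack of slabs, one for each summand, which we call \emph{pieces}. The piece of a summand $R$ is obtained from $F\times I$ by replacing $R\times I$ with the complementary sutured manifold $(G,R_-,R_+)$ of $R$. Correspondingly, $S^3$ is a connected sum of $3$-spheres, and each $G$ lies in its own summand.

The piece of a fiber surface is a product. In an \emph{annular} piece, $G$ is an unknotted solid torus $U$, and the core curve $c$ of $R$ winds $k$ times around it. In an \emph{atomic} piece, $G$ is a handlebody. Every piece is a rational homology product. The infinite cyclic cover $\wt X$ is a bi-infinite stack of pieces, separated by surfaces that we call \emph{levels}. Levels project to Seifert surfaces, and the Seifert form of a level adjacent to $G$ restricts to that of $R$.

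Consider a stack $Z\cdot p$ with $p$ annular or atomic. Suppose that $R_-$ \emph{runs down} through $Z$, meaning that it is the top of a product region $R_-\times I$ joining the faces of $Z$. Then $Z\cdot p\cong p\cdot Z^*$ with $Z^*$ homeomorphic to $Z$, and we say that $p$ \emph{slides} through $Z$.

\begin{lem}\label{lem:acyl}
For an atom, the subgroups $\pi_1R_\pm$ are malnormal in $\pi_1G$, and $G$ pared along its sutures is acylindrical.
\end{lem}

\begin{proof}
The manifold $G$ retracts to a graph with one vertex above the plane, one below, and one edge through each face of $\mathcal G$. Orient the edges of $\mathcal G$ from black to white. The inclusion of $R_+$ sends black vertices up, white vertices down, and each edge through the face on a fixed side, say the left. For $R_-$, up and down and left and right are exchanged. Both maps are immersions of graphs. Intersections of conjugates of $\pi_1R_\pm$ are therefore described by fiber products.

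Let $(u_i,v_i)$ be an immersed closed path in a fiber product, off the diagonal, whose $i$-th step crosses the face $f_i$. The edges $u_iu_{i+1}$ and $v_iv_{i+1}$ run in the same direction around $f_i$. Suppose first that their four ends are always distinct. The closed curve through $u_i,f_i,v_i,f_{i-1}$ then separates $u_{i+1}$ from $v_{i+1}$. Both lie on $f_{i+1}\neq f_i$, so $f_{i+1}=f_{i-1}$. By $(*)$, all edges $u_iu_{i+1}$ lie between the same two faces. Then $\mathcal G$ is a cycle, which is excluded.

The four ends are distinct whenever $u_i$ and $v_i$ have the same color. This proves malnormality. In the fiber product of $R_+$ with $R_-$ the colors differ, and by $(*)$ two ends coincide exactly when $u_i$ and $v_i$ are adjacent. In that case $u_{i+1}$ and $v_{i+1}$ are adjacent too. The adjacent pairs form disjoint circles in the fiber product, namely the left--right zigzags of $\mathcal G$, and these are the sutures. So every incompressible annulus with boundary in $R_-\cup R_+$ is homotopic into $\partial G$.
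\end{proof}

\begin{lem}\label{lem:noback}
Let $Z\cdot p$ be a slab in $\wt X$ that is a stack of pieces, possibly reordered by slides.
\begin{enumerate}
\item[(a)] If $p$ is atomic, then $Z$ is not of the form $Z'\cdot\bar p$.
\item[(b)] If $p$ is annular, then its curve does not run down to the curve of an annular piece of $Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y\subset\wt X$ be a slab that carries the rational homology. Then $H_2(\wt X,Y;\Z)$ is torsion-free of rank zero. So $H_1(Y;\Z)$ embeds in the Alexander module and is torsion-free.

In (a), the group $H_1(\bar p\cdot p)$ has the finite summand $H_1(G,R_-)$. It is non-trivial, because an alternating link with monic Alexander polynomial is fibered \cite{Mu1}.

In (b), take the highest such piece. The group $H_1(F)$ is the direct sum of the homology groups of the summands. Running through the piece of a fiber surface changes the class of a curve only in that summand, and running through another piece does not change it. So both annular pieces come from the same summand and have the same $k$. Sliding them together gives a slab with $k$-torsion in its homology.
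\end{proof}

\section{Division rings and independent subgroups}\label{sec:algebra}

Call a countable group $\Gamma$ \emph{admissible} if it has a free subgroup $\Phi$ of finite rank with the following property: $\Gamma$ is an increasing union of finitely generated, residually torsion-free nilpotent groups $\Gamma_*\supset\Phi$ such that $\Phi\to\Gamma_*$ induces an isomorphism of Malcev completions. We fix such a group for Sections~\ref{sec:algebra}--\ref{sec:moving}. It embeds in the Malcev completion of $\Phi$, and hence in the completed group algebra $\cO$ of $\Phi$ over $\Q$. In particular $\Gamma$ is locally indicable and contains no $\Z^2$.

For a locally indicable group $H$, let $\U(H)$ be the algebra of operators affiliated to its von Neumann algebra. The division closure $\D(H)$ of $\Q H$ in $\U(H)$ is a division ring closed under adjoints \cite{JL}. It is \emph{Hughes-free}: if $H=H_0\rtimes\Z$, then $\D(H)$ is the field of skew rational functions over $\D(H_0)$. We write $\D=\D(\Gamma)$. Coefficients of this kind were brought into concordance by Cochran--Orr--Teichner \cite{COT}. Following \cite{AJ}, we call $H\le\Gamma$ \emph{independent} if every derivation $H\to\D$ extends to $\Gamma$. Equivalently, $\D\otimes_HI_H\to\D\otimes_\Gamma I_\Gamma$ is injective, where $I$ denotes the augmentation ideal.

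\begin{lem}\label{lem:fox}
\begin{enumerate}
\item[(a)] A square matrix over $\Q\Gamma$ with invertible augmentation is invertible over $\D$.
\item[(b)] Elements of $\Gamma$ that are linearly independent in $H_1(\Gamma;\Q)$ freely generate an independent subgroup. If they form a basis, a derivation $\Gamma\to\D$ is determined by its values on them.
\item[(c)] For a closed oriented surface $S$ and any homomorphism $\pi_1S\to\Gamma$, the image of $H^1(\Gamma;\D)$ in $H^1(S;\D)$ is isotropic for the cup product.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be as in (a). It is invertible over $\cO$. Suppose also that $uA^{-1}v=0$ in $\cO$ for a row $u$ and a column $v$ over $\Q\Gamma$. Let $\Gamma_*$ contain all group elements involved, and let $\Gamma_j$ be its rational lower central quotients. The completion of $\Q\Gamma_j$ is a domain and a quotient of $\cO$. So over the Ore field of $\Q\Gamma_j$ the matrix $A$ is invertible and $\left(\begin{smallmatrix}A&v\\u&0\end{smallmatrix}\right)$ is not. Ranks over these fields converge to ranks over $\D$ by L\"uck approximation \cite{JL}. This proves (a) and shows that $uA^{-1}v=0$ in $\D$. Thus the subring $\mathcal R\subset\cO$ of all elements $uA^{-1}v$ maps to $\D$, compatibly with the involutions.

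Since $H_1(\Gamma_*,\Phi;\Q)=0$, the values of a derivation on generators of $\Gamma_*$ are determined from its values on $\Phi$ by a linear system as in (a). So the Fox derivatives $\Gamma\to\cO$ take values in $\mathcal R$, and they give a basis of the derivations $\Gamma\to\D$. Elements as in (b) extend to a free generating set of the Malcev completion, and (a) applies to their Jacobian. This proves (b).

The cup product of two Fox derivatives is a $2$-cocycle on $\Gamma$ with trivial coefficients in $\mathcal R$. Modulo any power of the augmentation ideal of $\cO$, it is pulled back from some $\Gamma_j$. The map $H_2(\Gamma_{j+1};\Q)\to H_2(\Gamma_j;\Q)$ is zero, as for free nilpotent groups. So the cocycle vanishes on $[S]$.
\end{proof}

\begin{lem}\label{lem:free}
Let $\Lambda\le\Gamma$ be independent and free of rank $n$.
\begin{enumerate}
\item[(a)] For $h\notin\Lambda$, the group $\Lambda\cap h\Lambda h^{-1}$ is cyclic.
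\item[(b)] Let $r_1,\dots,r_n\in\Lambda$ be linearly independent in $H_1(\Gamma;\Q)$. If an independent subgroup $H$ contains them, then $H\cap\Lambda$ has rank $n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $E\le\Lambda$, the module $I_E$ is a direct summand of $I_\Lambda$ over $E$, and $\U(E)\otimes_E\Q\Lambda$ embeds in $\U(\Lambda)$. Hence
\begin{equation}\label{eq:inj}
\U(E)\otimes_EI_E\longrightarrow\U(\Lambda)\otimes_\Lambda I_\Lambda\quad\text{is injective.}
\end{equation}
If $E=\Lambda\cap h\Lambda h^{-1}$ is not cyclic, pick a non-zero class in $H_1(E;\D(E))$. The two inclusions of $E$ in $\Lambda$ send it to non-zero vectors in $\D(\Lambda)^n$ and in $(h\D(\Lambda))^n$. These differ but have the same image in $H_1(\Gamma;\D)$, contradicting independence.

Now let $E=H\cap\Lambda$ and $x\in E$. By Lemma~\ref{lem:fox}, $x-1=\sum a_i(r_i-1)$ in $\D\otimes I_\Gamma$ for unique $a_i$, and $a_i\in\D(\Lambda)$. The relation holds in $\D\otimes_HI_H$ too, so $a_i\in\D(H)$. Hence $a_i\in\U(E)$. By \eqref{eq:inj}, the $r_i-1$ span $\U(E)\otimes_EI_E$, so the free group $E$ has rank at most $n$. Homology gives the other inequality.
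\end{proof}

\begin{lem}\label{lem:hughes}
For every $H\le\Gamma$ we have $\D\cap\U(H)=\D(H)$.
\end{lem}

\begin{proof}
We use Hughes's induction in the form of \cite{DHS}; see also \cite[Sections 1.4, 4 and 5]{JL}. Elements of $\D$ have a complexity in a well-ordered set, unchanged by multiplication with group elements. If $x$ is not a scalar multiple of a group element, then $x=yh$ with $h\in\Gamma$ and $y\in\D(S)$, where $S=S_0\rtimes\Z$ is finitely generated and all terms of the Laurent series of $y$ have smaller complexity than $x$.

Let $x\in\U(H)$. The polar part of $x$ is supported on both $Sh$ and $H$, so these sets meet. After translating by $H$, we may assume $x\in\D(S)$. The double $\Gamma*_H\Gamma$ folds onto $\Gamma$ with free kernel, so it is locally indicable. The two images of $x$ in its division ring agree. By Hughes-freeness, so do the two images of each term of the Laurent series of $x$. These terms therefore lie in $\U(S\cap H)$, and by induction in $\D(S\cap H)$.

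If $S\cap H\subset S_0$ we are done. Otherwise $x$ is a Laurent series over $\D(S_0\cap H)$ in one element of $S\cap H$. Its coefficients eventually satisfy a linear recurrence over $\D(S_0)$, since $x\in\D(S)$. By linear algebra they satisfy one over $\D(S_0\cap H)$. So $x\in\D(S\cap H)$.
\end{proof}

Let $S$ be a compact surface with a homomorphism $\pi_1S\to\Gamma$. A subspace $L\subset H^1(S;\D)$ determines a closed invariant subspace, of the same dimension, of the reduced $\ell^2$-cohomology of the $\Gamma$-cover $\wt S$ \cite[Chapters 6 and 8]{Lu}. We denote it by $L$ as well. A subgroup $H$ containing the image of $\pi_1S$ partitions the components of $\wt S$ into \emph{$H$-blocks}, one for each coset. We say that $L$ is \emph{defined over $H$} if it is spanned by classes with coefficients in $\D(H)$. By Lemma~\ref{lem:hughes}, applied to a reduced echelon basis, this holds if and only if $L$ splits as a sum over the $H$-blocks.

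\section{Filling surfaces with Kleinian manifolds}\label{sec:cores}

Let $\Sigma$ be a closed connected oriented surface of genus $g\ge2$ with a homomorphism $\pi_1\Sigma\to\Gamma$. Let $L(\Sigma)$ be the image of $H^1(\Gamma;\D)$ in $H^1(\Sigma;\D)$. We call $\Sigma$ \emph{Lagrangian} if $\dim L(\Sigma)=g-1$. A \emph{core} is a compact oriented irreducible $3$-manifold $N$ with connected boundary of genus at least $2$, together with an embedding of $\pi_1N$ as an independent subgroup of $\Gamma$. By duality, the boundary of a core is Lagrangian. The aim of this section is the converse.

\begin{theorem}\label{thm:core}
Every Lagrangian surface $\Sigma$ bounds a core $N(\Sigma)$. Its fundamental group is the smallest subgroup over which $L(\Sigma)$ is defined, and $H_2(N(\Sigma);\Q)=0$. If $N$ is any compact oriented irreducible $3$-manifold with $\partial N=\Sigma$ such that $\pi_1\Sigma\to\Gamma$ extends to an injection of $\pi_1N$, then $N\cong N(\Sigma)$ rel boundary.
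\end{theorem}

We first compute the cohomology of a given Kleinian group. Let $\cL_0$ be the space of forms $du$ with $u\in W^{1,2}(\RS)$. Its orthogonal complement among square-integrable $1$-forms is $*\cL_0$. If $e$ is an indicator function and $e\,du$ is closed for all smooth $u$, then $e$ is constant almost everywhere. We refer to this fact by saying that $\cL_0$ is \emph{indecomposable}.

\begin{lem}\label{lem:klein}
Let $H\le\Gamma$ act as a non-elementary geometrically finite Kleinian group with domain of discontinuity $\Omega\ne\emptyset$ and pared manifold $(N,\gamma)$. On each $H$-block, the image of $H^1(N;\D)$ in $H^1(\partial N\setminus\gamma;\D)$ is given by the classes of the forms in $\cL_0$. If $\partial N\setminus\gamma$ is connected, $H$ is the smallest subgroup over which this image is defined.
\end{lem}

\begin{proof}
The square-integrable harmonic forms on $\Omega$ have $H$-dimension $|\chi(\partial N)|$. They map injectively, with dense image, to the $\ell^2$-cohomology of $\partial N\setminus\gamma$ \cite{Do,ChG}. The limit set has measure zero, so the harmonic part of $\cL_0$ has half of this dimension. For $x\in\Omega$, the spherical derivatives satisfy $\sum_h|h'(x)|^2<\infty$. So a smooth function on $\RS$ has square-summable differences along the edges of a Cayley graph on the orbit $Hx$. Hence the classes from $\cL_0$ lie in the image, and equality follows by dimension. The last statement follows from indecomposability.
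\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Write $L=L(\Sigma)$. Homology commutes with increasing unions, so in constructing $N(\Sigma)$ we may assume that $\Gamma$ is finitely generated. Fix a conformal structure on $\Sigma$. Let $\cL$ be the space of closed square-integrable $1$-forms on $\wt\Sigma$ with class in $L$. It is isotropic by Lemma~\ref{lem:fox}(c), and $L$ is half-dimensional, so $\cL^\perp=*\cL$. We proceed in three steps.

\begin{claim}\label{c:unif}
There are a subgroup $H$ and a conformal embedding of an $H$-block $\Omega$ in $\RS$, with image of full measure, such that $H$ acts by M\"obius transformations and $\cL$ is the sum of the translates of $\cL_0$.
\end{claim}
\begin{claim}\label{c:finite}
The group $H$ is convex cocompact.
\end{claim}
\begin{claim}\label{c:h2}
The manifold $N=(\mathbb H^3\cup\Omega)/H$ has $H_2(N;\Q)=0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{c:unif}]
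We adapt the Hilbert--Koebe uniformization of planar surfaces by dipole potentials. For $u\in W^{1,2}_{\rm loc}(\wt\Sigma)$, let $\bar u\colon\Gamma\to\mathbb R$ record the averages of $u$ over the lifts of a fixed small disk. Let $\mathcal A$ consist of those $u$ with $du\in L^2$ and $\sum_h|\bar u(hs)-\bar u(h)|^2<\infty$ for all $s\in\Gamma$. Every $\ell^2$-valued cocycle on $\Gamma$ is the coboundary of a function on $\Gamma$, so $d\mathcal A$ is a dense subspace of $\cL$. By the Poincar\'e inequality, a Lipschitz function of finitely many elements of $\mathcal A$ lies in $\mathcal A$.

Let $q\in\wt\Sigma$, and let $\sigma$ be a compactly supported function, smooth away from $q$ and equal to $1/z$ in a chart at $q$. Since $\cL^\perp=*\cL$, taking $(0,1)$-parts is an isomorphism from $\cL\otimes\mathbb C$ onto the square-integrable $(0,1)$-forms. So there is a unique $\alpha\in\cL\otimes\mathbb C$ for which $\omega_q=d\sigma+\alpha$ is meromorphic. Up to a scalar, $\omega_q$ depends only on $q$.

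Choose $u_j\in\mathcal A\otimes\mathbb C$ with $du_j\to\alpha$ and with mean zero near $q$. Along a subsequence, $\sigma+u_j$ converges almost everywhere on each component, either to a primitive of $\omega_q$ or to $\infty$. Call the limit $w\colon\wt\Sigma\to\RS$, and let $\Omega$ be the union of the components on which $w$ is non-constant. For $\varphi\in C^\infty(\RS)$, the functions $\varphi(\sigma+u_j)$ have bounded energy once $\sigma$ is smoothed near $q$. Taking a weak limit gives $d(\varphi\circ w)\in\cL$.

By isotropy, $\int w^*(d\varphi\wedge d\psi)=0$ for all $\varphi,\psi\in C^\infty(\RS)$. The number of preimages of a point under $w|_\Omega$ is integrable, so it is constant almost everywhere. It equals $1$, because $w$ has a simple pole at $q$ and finite Euclidean area away from $q$. So $w$ embeds $\Omega$ with image of full measure, and $w^*\cL_0$ is a direct summand of $\cL$.

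For $q'\in\Omega\setminus\{q\}$, uniqueness shows that $\omega_{q'}$ is a multiple of $d\bigl(1/(w-w(q'))\bigr)$ on $\Omega$ and vanishes elsewhere. Likewise $\omega_q$ is supported on $\Omega$. Hence the sets $\Omega$ arising from different points partition $\wt\Sigma$, and they are the blocks of the stabilizer $H$ of one of them. The vector fields $1/\omega_{q'}$ are multiples of $(w-w(q'))^2\partial_w$ and span $\mathfrak{sl}_2$. An element of $H$ induces an automorphism of this Lie algebra, so it acts on $w(\Omega)$ by a M\"obius transformation.
\end{proof}

\begin{proof}[Proof of Claim~\ref{c:finite}]
The set $\Omega$ is dense and $\Omega/H=\Sigma$ is compact, so $H$ is Kleinian with domain of discontinuity $\Omega$. The space $L$ is defined over $H$, hence over a finitely generated subgroup of $H$. By indecomposability this subgroup is $H$. As $H$ contains no $\Z^2$, it is abstractly isomorphic to a convex cocompact group. So it acts on a CAT(0) cube complex with undistorted orbits \cite{Wi}. Let $|h|$ be the number of hyperplanes separating a base vertex from its image under $h$.

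We next use a version of Linnell's finite rank commutator argument \cite{Li}. Give each hyperplane the sign $-1$ with probability $\varepsilon$, independently, and let $\theta_h$ be the product of the signs of the $|h|$ separating hyperplanes. Then $h\mapsto\theta_hh$ defines a trace-preserving embedding $x\mapsto x_\varepsilon$ of $\U(H)$ in the affiliated algebra of the crossed product. The elements $x$ with $\operatorname{rank}(x_\varepsilon-x)=O(\varepsilon)$ form a division closed ring containing $\Q H$, so they include $\D(H)$.

Call a bounded equivariant operator $x$ \emph{tame} if $\|x_\varepsilon-x\|_2^2=O(\varepsilon)$. By Fatou's lemma this means $\sum_h|h|\,\|x(h)\|^2<\infty$, where $\|x(h)\|$ is the Hilbert--Schmidt norm of the coefficient of $h$. Sums, products, adjoints and bounded inverses of tame operators are tame. The orthogonal projection $P$ onto $L$ in the harmonic $\ell^2$-cochains has entries in $\D(H)$, so it is tame.

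The stabilizer of a component of $\Omega$ is non-elementary, so the Laplacian on functions has a spectral gap \cite{Br}. Its Green function is therefore square-integrable against an exponential weight. Away from the diagonal, the same holds for the kernel of the projection $P_{\rm ex}=d\Delta^{-1}d^*$. So the map $J$ that takes the Whitney form of a cochain and applies $1-P_{\rm ex}$ is tame. It is bounded below on the image of $P$ \cite{Do}. The projection onto $\cL_0$ is
\[
P_{\rm ex}+JP\,(PJ^*JP+1-P)^{-1}PJ^*,
\]
and the second term is tame. On the other hand, the kernel of this projection is the Beurling kernel, whose norm is a constant times $|x-y|^{-2}$. For a compact fundamental domain $\Omega_0\subset\Omega$ we conclude that
\begin{equation}\label{eq:sum}
\sum_h|h|\iint_{\Omega_0\times h\Omega_0}\frac{dx\,dy}{|x-y|^4}<\infty,
\end{equation}
where finitely many $h$ are omitted.

The measure in \eqref{eq:sum} is the Liouville measure on geodesics in $\mathbb H^3$, and almost every geodesic has both ends in $\Omega$. A geodesic from $\Omega_0$ to $h\Omega_0$ meets the unit neighborhood of the convex hull of the limit set in a segment of length $O(|h|+1)$. It misses this neighborhood if its ends are close enough. So the unit neighborhood of the convex core has finite volume, and $H$ is geometrically finite \cite{Bow}. There are no cusps, since $\Omega/H$ is compact and $H$ contains no $\Z^2$.
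\end{proof}

\begin{proof}[Proof of Claim~\ref{c:h2}]
Let $z\in H^1(N,\Sigma;\Z)$ be non-zero and dual to a closed surface $S$. Regard $z$ as a homomorphism $H\to\Z$. Differentiating Laurent series gives a derivation $\delta$ of $\D(H)$ with $\delta h=z(h)h$ and kernel $\D(\ker z)$. It acts on $H^1(\Sigma;\D(H))$, since $z$ vanishes on $\pi_1\Sigma$. For a cocycle $f$ on $N$ we have $d(\delta f)=\pm z\cup f$. By Stokes's theorem and Lemma~\ref{lem:fox}(c), cocycles $f,f'$ that come from $\Gamma$ satisfy
\[
\langle\delta f,f'\rangle_\Sigma=\pm\langle f,f'\rangle_S=0.
\]
So $\delta L\subset L^\perp=L$, and $\delta$ kills the entries of a reduced echelon basis of $L$. Then $L$ is defined over $\ker z$, contradicting Lemma~\ref{lem:klein}.
\end{proof}

Since $N$ collapses to a $2$-complex, Claim~\ref{c:h2} and Lemma~\ref{lem:fox}(a) give $H_2(N;\D)=0$. So $H^1(N;\D)$ has dimension $g-1$, and $H^1(\Gamma;\D)$ surjects onto it. Thus $N$ is a core.

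Finally, any manifold $N$ as in the last statement has a convex cocompact structure \cite{Mo}. The image of $H^1(N;\D)$ is a Lagrangian containing $L$, so it equals $L$. Hence $\pi_1N=H$ by Lemma~\ref{lem:klein}. The resulting homotopy equivalence $N\to N(\Sigma)$ is the identity on $\Sigma$, so it is homotopic rel $\Sigma$ to a homeomorphism \cite[Theorem 13.6]{He}.
\end{proof}

\section{Moving a surface across a summand}\label{sec:moving}

Let $\Sigma=C\cup R_-$ and $\Sigma'=C\cup R_+$ be the ends of $Y=(C\times I)\cup G$, where $G$ belongs to an annulus or an atom. Suppose given a homomorphism $\pi_1Y\to\Gamma$ for which $\Sigma$ and $\Sigma'$ are Lagrangian and $H_1(G;\Q)\to H_1(\Gamma;\Q)$ is injective. We will prove the following two statements.

\begin{prop}\label{prop:annulus}
In the annular case, $N(\Sigma)=N_0\cup Q$ and $N(\Sigma')=N_0\cup Q'$. Here $\partial N_0$ is the union of $C$ and an annulus, and $Q,Q'$ are solid tori attached along this annulus. If $c$ is not a proper power in $\pi_1N(\Sigma)$, then $N(\Sigma')=N(\Sigma)\cup Y$.
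\end{prop}

\begin{prop}\label{prop:atom}
In the atomic case, $N(\Sigma')=N(\Sigma)\cup Y$ or $N(\Sigma)=N(\Sigma')\cup Y$.
\end{prop}

We use the annulus theorem and characteristic submanifolds \cite{JS,Jo} freely. A \emph{root torus} is a solid torus that meets the boundary in a single annulus, which winds at least twice around it. Consider an essential annulus with both ends on one face of a rational homology product that is irreducible and has no $\Z^2$ in its fundamental group. It is homologous to a subsurface of that face, and this subsurface is an annulus since homology products are taut. So the annulus cuts off a root torus.

\begin{proof}[Proof of Proposition~\ref{prop:annulus}]
If $c$ is a proper power, there is an essential annulus with both ends in $R_-$, and it cuts off a root torus $Q$. Otherwise let $Q$ be a collar of $R_-$. The complement $N_0$ is a core, since derivations extend over a root of $c$. There is no essential annulus in $N_0$ with both ends parallel to $c$, as a second root torus would produce a $\Z^2$. So $N_0$ has a geometrically finite structure with $c$ parabolic \cite{Mo}. Define $N_0'$ and $Q'$ from $\Sigma'$ in the same way.

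The surface $C$ is connected, since $c$ is non-zero in homology. By Lemma~\ref{lem:klein}, $\pi_1N_0$ and $\pi_1N_0'$ are both equal to the smallest subgroup over which the image of $H^1(\Gamma;\D)$ in $H^1(C;\D)$ is defined. The homomorphisms from $\pi_1\partial N_0$ and $\pi_1\partial N_0'$ agree on $C$, and their values on a stable letter differ by an element that commutes with $c$. This element lies in $\pi_1N_0$, so it is a power of $c$. After a Dehn twist the two surfaces therefore agree over $\Gamma$, and $N_0\cong N_0'$ by Theorem~\ref{thm:core}. If $Q$ is a collar, then $Q\cup U$ and $Q'$ are solid tori with the same boundary. The meridian of each generates the kernel of the map to $\Gamma$, so they agree.
\end{proof}

For atoms we need two lemmas.

\begin{lem}\label{lem:embed}
Let $N$ be a core with $\partial N=C\cup R$, where $R$ is connected, $\chi(R)<0$ and $H_1(R;\Q)$ injects in $H_1(\Gamma;\Q)$. Let $\pi_1R\le\Lambda\le\pi_1N$ with $\Lambda$ free of rank $b_1(R)$. Let $G_\Lambda$ be the handlebody compactifying the corresponding cover, and write $\partial G_\Lambda=R\cup R'$. If $\pi_1R'$ is malnormal in $\Lambda$, then $N=N(C\cup R')\cup_{R'}G_\Lambda$.
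\end{lem}

\begin{proof}
The handlebody $G_\Lambda$ is a rational homology product, so $R'$ is connected and incompressible. Realize $H=\pi_1N$ as a convex cocompact group. The lifts of $R'$ to the domain of $\Lambda$ form a null sequence of Jordan domains. Limit sets of convex cocompact subgroups meet in the limit set of their intersection \cite{SS}, so by malnormality these domains have disjoint closures. Their complement $\mathcal X\subset\RS$ therefore cannot be disconnected by removing a finite set. It consists of the limit set of $\Lambda$ and one $\Lambda$-orbit of lifts of $R$.

For $h\in H\setminus\Lambda$, the set $\mathcal X\cap h\mathcal X$ has at most two points by Lemma~\ref{lem:free}(a). So $h\mathcal X$ lies in the closure of one Jordan domain. The $H$-translates of the boundary curves thus form a null sequence of pairwise non-crossing curves, and they are dual to a simplicial tree. This gives $H=\Lambda*_{\pi_1R'}H''$, where $H''$ is the stabilizer of the vertex on the other side of a curve from $\mathcal X$. A lift of a component of $C$ is separated from an adjacent lift of $R$ by exactly one curve. So $H''$ contains the image of $\pi_1(C\cup R')$.

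Restriction $H^1(H;\D)\to H^1(H'';\D)$ is an isomorphism by Mayer--Vietoris. So $L(C\cup R')$, which has the same dimension as $L(C\cup R)$, is defined over $H''$. Hence $\pi_1N(C\cup R')\le H''$, and the fundamental group of $N(C\cup R')\cup G_\Lambda$ injects in $H$. Now apply Theorem~\ref{thm:core}.
\end{proof}

If $\Lambda=\pi_1G$ for an atom and $R=R_\pm$, then $G_\Lambda\cong G$ rel $R$. Indeed, $G$ is acylindrical by Lemma~\ref{lem:acyl}, so the pared homotopy equivalence is homotopic to a homeomorphism \cite{Jo}. Lemma~\ref{lem:embed} therefore applies in this case.

\begin{lem}\label{lem:max}
For an atom, a subgroup of rank $b_1(R)$ between $\pi_1R_\pm$ and $\pi_1G$ is one of these two groups.
\end{lem}

\begin{proof}
We treat $R_-$. No proper free factor of such a subgroup contains $\pi_1R_-$, so its Stallings graph is a quotient of that of $\pi_1R_-$. Hence there are finitely many such subgroups. Let $E$ be minimal among those different from $\pi_1R_-$, and write $\partial G_E=R_-\cup R'$. If $\pi_1R'$ were not malnormal in $E$, then $G_E$ would have a root torus on $R'$. By minimality its complement would have fundamental group $\pi_1R_-$, contradicting the malnormality of $\pi_1R_-$.

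So Lemma~\ref{lem:embed} applies with $N=G$ and $\Gamma=\pi_1G$, and it embeds $R'$ in $G$ as a minimal genus Seifert surface for $\partial R$. Condition $(*)$ says that the Hirasawa--Sakuma graph $\theta$ of the diagram is empty. In that case the minimal genus Seifert surface of a prime special alternating link is unique up to isotopy \cite{HS,Ban}. Disjoint isotopic incompressible surfaces are parallel \cite{Wa}, so $R'$ is parallel to $R_+$ and $E=\pi_1G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:atom}]
Put $\Lambda=\pi_1G$, $H=\pi_1N(\Sigma)$ and $H'=\pi_1N(\Sigma')$. If $\Lambda$ lies in $H$ or in $H'$, we are done by Lemma~\ref{lem:embed}. Otherwise Lemmas~\ref{lem:free}(b) and~\ref{lem:max} give
\begin{equation}\label{eq:min}
H\cap\Lambda=\pi_1R_-,\qquad H'\cap\Lambda=\pi_1R_+.
\end{equation}
We rule this out by a convexity argument modeled on Kempf--Ness \cite{KN}.

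By Lemma~\ref{lem:acyl} and Thurston's theorem \cite{Mo}, $G$ has a hyperbolic structure with parabolic sutures and totally geodesic faces. The domain of $\Lambda$ is then a union of round disks. Let $V_\pm$ be the spaces of square-integrable harmonic forms on the $\Gamma$-covers of $R_\pm$, and let $V_C$ be the $\ell^2$-cohomology of $C$. The image of $H^1(G)$ is the graph of a closed injective operator $T\colon V_-\to V_+$ with dense image. Since the sutures are $\D$-acyclic, we may regard $L=L(\Sigma)$ as a subspace of $V_C\oplus V_-$, and then $L(\Sigma')=(1\oplus T)L$.

The reflection in the graph of $T$ has the diagonal block
\[
b=(1-T^*T)(1+T^*T)^{-1}
\]
on $V_-$. Its block on $V_+$ is $-b$ once we identify $V_+$ with $V_-$ by the polar part of $T$. By Lemma~\ref{lem:klein}, this reflection is the reflection in $\cL_0$. It sends a harmonic form on a round disk to its mirror image on the complementary disk. So for lifts $D,D'$ of $R_-$, the block $b_{DD'}$ has dense image if $D,D'$ are distinct disks of the same $\Lambda$-block, and it vanishes otherwise. The same holds for the lifts of $R_+$.

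Extend $b$ by zero on $V_C$. It is a strictly decreasing function of $A=1\oplus|T|$. Let $P$ and $P'$ be the projections onto $L$ and $AL$, and let $\operatorname{tr}$ be the von Neumann trace. The projection $P$ preserves $H$-blocks. By \eqref{eq:min}, an $H$-block and a $\Lambda$-block share at most one disk. So $\operatorname{tr}(bP)=0$, and in the same way $\operatorname{tr}(bP')=0$.

Let $a$ be a bounded non-decreasing function of $A$, and let $P_s$ be the projection onto $e^{sa}L_1$ for a closed invariant subspace $L_1$. Then
\[
\frac d{ds}\operatorname{tr}(bP_s)=\operatorname{tr}\bigl([P_s,b]^*[P_s,a]\bigr)=\iint\bigl(b(x)-b(y)\bigr)\bigl(a(x)-a(y)\bigr)\,d\mu_s\le0,
\]
where $\mu_s$ is the joint spectral measure of $P_s$ for left and right multiplication by $A$. Apply this first to $a=\arctan\log A$, and then to truncations of $\log A-a$. The resulting subspaces agree with $AL$ up to arbitrarily small dimension. The total change of the trace is zero, so the derivative vanishes during the first step. There $a$ is strictly increasing, and hence $[P,b]=0$.

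Let $\wt C$ be a lift of a component of $C$, let $D$ be a disk in its $H$-block, and let $D'\ne D$ lie in the $\Lambda$-block of $D$. Then
\[
P_{\wt CD}\,b_{DD'}=(Pb)_{\wt CD'}=(bP)_{\wt CD'}=0,
\]
so $P_{\wt CD}=0$. Thus $L$ splits along $V_C\oplus V_-$. It surjects onto $H^1(R_-;\D)$ by Lemma~\ref{lem:fox}(b), so it contains this non-zero symplectic subspace. This contradicts isotropy.
\end{proof}

\section{Tautness from a definite 4-manifold}\label{sec:taut}

Let $K_0,K_1$ be non-trivial positive knots, with exteriors $X_i$ and with Seifert surfaces $F_i$ of genus $g_i$ as in Section~\ref{sec:summands}. Let $W$ be the exterior of a homotopy-ribbon disk for $K_0\#-K_1$, so that $\partial W=M=X_0\cup-X_1$. Let $\Gamma$ be the image of $\pi_1\wt W$ in its Malcev completion, where $\wt W$ is the infinite cyclic cover. The deck transformation $t$ acts on $\Gamma$, and $t-1$ is invertible on $H_1(\Gamma;\Q)=H_1(\wt W;\Q)$.

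For $a,b\in\Z$, let $\Sigma(a,b)\subset\wt M$ consist of level $a$ of $\wt X_0$, level $b$ of $\wt X_1$, and the annulus between their boundaries. Its genus is $g=g_0+g_1$.

\begin{lem}\label{lem:disk}
The group $\Gamma$ is admissible, and every $\Sigma(a,b)$ is Lagrangian. For every annular or atomic piece of $\wt M$, the map $H_1(G;\Q)\to H_1(\Gamma;\Q)$ is injective.
\end{lem}

\begin{proof}
The map $\pi_1\wt M\to\pi_1\wt W$ is onto. By Milnor duality \cite{Mi}, $H_2(\wt W;\Q)=0$ and $H_1(\wt W;\Q)=\Q^g$. By Stallings's theorem \cite{St}, lifts of a homology basis freely generate the Malcev completion. The group $\Gamma$ is the union of the images of the fundamental groups of finite stacks in $\wt M$. The rational first homology of each image is a quotient of $H_1(\Sigma(a,b);\Q)$, so it equals $\Q^g$ for long stacks. Thus $\Gamma$ is admissible. By Lemma~\ref{lem:fox}(b), $H^1(\Gamma;\D)$ has dimension $g-1$ and injects in $H^1(\Sigma(a,b);\D)$.

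For a Seifert surface of a slice knot, the Seifert form vanishes on the kernel of the map to $H_1(\wt W;\Q)$. It is definite on $H_1(R;\Q)$, which proves the last statement.
\end{proof}

Write $N(a,b)$ for the core of $\Sigma(a,b)$. It is a sutured manifold with top $F_0$ and bottom $F_1$, and $H_1(N(a,b);\Q)\cong H_1(\Gamma;\Q)$ by Theorem~\ref{thm:core}.

\begin{prop}\label{prop:taut}
We have $g_0=g_1$, and every $N(a,b)$ is a taut slab.
\end{prop}

\begin{proof}
Let $F'\subset N(a,b)$ be a connected oriented surface with $\partial F'=\partial F_0$. Since $H_2(N(a,b);\Q)=0$ and the two knots play symmetric roles, it suffices to show $g(F')\ge g_0$.

Increase $a$ through one period, and then $b$ through one period. To each step $\Sigma\to\Sigma'$ across a cobordism $Y$ we assign a $4$-manifold whose boundary contains $N(\Sigma)\cup Y\cup N(\Sigma')$. For a product or atomic piece, take the larger core times $I$, using Proposition~\ref{prop:atom}. For an annular piece, let $A$ be the annulus of Proposition~\ref{prop:annulus}. Take
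\[
(N_0\times I)\cup_{A\times I}(S\times I),\qquad\text{where}\quad S=Q\cup U\cup Q'\cup(A\times I).
\]
It has $S$ as an extra boundary component. The manifold $S$ is Seifert fibered over $S^2$ with fiber $c$. Its Euler number is zero, since $c\ne0$ in $H_1(\Gamma;\Q)$.

Glue these $4$-manifolds cyclically, closing up by $t$. We obtain a smooth manifold $W'$ with boundary $M\sqcup\bigsqcup_jS_j$. Each block has rational first homology $H_1(\Gamma;\Q)$, on which $t-1$ is invertible. By Mayer--Vietoris, $H_1(W';\Q)=\Q$ is generated by a meridian, and $H_2(W';\Q)$ is carried by the $S_j$. Attach $B^4$ along $X_1$. The result has boundary $S^3\sqcup\bigsqcup_jS_j$, with $K_0\subset S^3$. It has $b_1=0$ and zero intersection form.

The cores of the solid tori $U$ of $X_0$ form an unlink in $S^3$. Attach $(-1)$-framed $2$-handles along $k-1$ unlinked parallel copies of each core, and call the result $V'$. Its intersection form is negative semi-definite. The handles miss $F_0$, and each removes one full twist from an annulus. So the new boundary sphere contains a knot $K^+$ with Seifert surface $F_0$, in which all the annuli have become positive Hopf bands. This surface is quasipositive, so $\tau(K^+)=g_0$ \cite{Liv}.

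Each $S_j$ is cut off from $V'$ by a lens space, possibly $S^3$. To see this, enlarge $S_j\times I$ along $U$ as follows. If $U\subset X_0$, add the $k-1$ handles. If $U\subset X_1$, add a neighborhood of a standard disk in $B^4$ bounded by the core of $U$; these disks can be chosen disjoint. In both cases the outer boundary of the enlarged region is $S_j$ with $U$ replaced by a solid torus in which $c$ is a longitude. It has at most two singular fibers. Its Euler number is non-zero, because the filling slope has changed. So it is a lens space.

Replace each region by a negative definite linear plumbing with the same boundary. We get a smooth $4$-manifold $V$ with $\partial V=S^3$ and $b_1(V)=b_2^+(V)=0$. In $V$, the knot $K^+$ bounds $F'$, which is rationally homologous to $F_0\subset\partial V$. For such a surface, $\tau(K^+)\le g(F')$ by \cite[Theorem 1.1]{OS}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

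Adding a trefoil to both knots, we may assume that they are non-trivial, and we keep the notation of Section~\ref{sec:taut}. A taut slab is $\ell^2$-acyclic relative to each face \cite{Her}. So if a taut core is cut into slabs, these slabs are again taut cores, and their faces have independent fundamental groups. Let $\ell(A)$ be the largest number of non-product slabs into which a taut slab $A$ can be cut. It is finite by Haken finiteness.

We will also use cancellation: if two taut cores $A\cdot p$ and $A'\cdot p$ agree rel boundary, so do $A$ and $A'$. Indeed, a homomorphism $\pi_1p\to\Gamma$ is determined by its restriction to a face, as one sees in Malcev completions, so Theorem~\ref{thm:core} applies.

\begin{lem}\label{lem:slide}
Suppose that a taut core $A\cdot Z$ is of the form $N'\cdot p$, where $p$ is an atomic piece or the mirror image of one. Then either $Z=Z'\cdot p$, or the top face $R$ of the atom runs down through $Z$ and $A=A'\cdot p$.
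\end{lem}

\begin{proof}
Let $\Lambda=\pi_1G$ act on the Bass--Serre tree of $A\cdot Z$. At a vertex fixed by $\pi_1R$, the stabilizer in $\Lambda$ is $\pi_1R$ or $\Lambda$, by Lemmas~\ref{lem:free}(b) and~\ref{lem:max}. The group $\Lambda$ does not split over a subgroup of $\pi_1R$ relative to $\pi_1R$, since a dual essential surface would be boundary parallel by Lemma~\ref{lem:acyl} and \cite{Wa}. So a vertex with stabilizer $\pi_1R$ lies outside the minimal subtree, and $\pi_1R$ fixes the edge leading towards that subtree. It cannot fix two edges, by Lemma~\ref{lem:free}(a).

Thus either $\Lambda\le\pi_1Z$, or $\pi_1R$ fixes an edge at the vertex of $Z$ and $\Lambda$ fixes its other end. In the second case $R$ runs down through $Z$ by the enclosing theorem. Lemma~\ref{lem:embed} completes the proof.
\end{proof}

For annular pieces the following observation plays the same role. Suppose that a curve $c$ on top of a taut core $A\cdot Z$ is a proper power. Then $c$ lies on a characteristic solid torus with singular core. The middle surface cuts it into characteristic solid tori of $A$ and $Z$, exactly one of which has a singular core. In a slab that is a rational homology product, each of these meets each face in at most one annulus.

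\begin{claim}\label{c:add}
For fixed $b$ and all large $a$, the core $N(a+1,b)$ is obtained from $N(a,b)$ by stacking the next piece of $\wt X_0$ on top.
\end{claim}

\begin{proof}
As $a$ increases, we maintain a decomposition $N(a,b)=A\cdot Z$ along a surface $F$. Here $Z$ is a stack of pieces of $\wt X_0$ that ends at level $a$, and initially it is empty. If the next piece $p$ is stacked on top, we append it to $Z$. We call the other steps exceptional.

In an exceptional atomic step, $N(a,b)=N(a+1,b)\cdot\bar p$. By Lemmas~\ref{lem:slide} and~\ref{lem:noback}(a), $p$ slides through $Z$ and $A=A'\cdot\bar p$. Hence $N(a+1,b)=A'\cdot Z^*$.

In an exceptional annular step, $c$ is a proper power by Proposition~\ref{prop:annulus}. The root tori of $Z$ come from its annular pieces. So by Lemma~\ref{lem:noback}(b), $c$ runs down to a characteristic solid torus of $A$. Either this torus has a singular core, or it meets $F$ in a second annulus, which runs up to an annular piece of $Z$. In the latter case, slide that piece down and count it as part of $A$. In both cases $p$ slides through $Z$, and the step refills a characteristic solid torus of $A$ that is not a product region.

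Let $A^\circ$ be obtained from $A$ by making the cores of all tori refilled so far into regular fibers. Deleting an atom lowers $\ell(A^\circ)$, and so does the first refilling of a torus with singular core. After finitely many steps, neither occurs again. From then on $A^\circ$ is constant, and each exceptional step slides an annular piece down to one of a fixed finite set of disjoint curves in $F$. By Lemma~\ref{lem:noback}(b), no curve is used twice.
\end{proof}

The same holds when $b$ decreases, with the pieces of $\wt X_1$ stacked underneath. Let $Y_i$ be one period of $\wt X_i$. By $t$-equivariance, some $N=N(a,0)$ has the property that all the slabs $Y_1^j\cdot N\cdot Y_0^j$ are taut cores, and that $t$ gives a homeomorphism
\begin{equation}\label{eq:conj}
N\cdot Y_0\cong Y_1\cdot N\quad\text{rel boundary.}
\end{equation}
Consider all solutions of \eqref{eq:conj} obtained from this one by moving the faces of $N$ across pieces, with $Y_0$ and $Y_1$ cyclically permuted accordingly. Choose one with $\ell(N)$ minimal. We still have $H_1(N;\Q)=H_1(\Gamma;\Q)$.

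\begin{claim}\label{c:slide}
The pieces of $Y_0$ slide through $N$ one after another, and together they form $Y_1$.
\end{claim}

\begin{proof}
We cancel the pieces of $Y_0$ from the top of \eqref{eq:conj}. At each stage we have $N\cdot Z\cong Z'\cdot N^*$, where $Z$ and $Z'$ are bottom parts of $Y_0$ and $Y_1$, and $N^*\cong N$ is again a solution of \eqref{eq:conj}. Let $p$ be the top non-product piece of $Z$. The slab $Z'$ is a rational homology product. So by Lemma~\ref{lem:slide} and the observation after it, either $N^*=N'\cdot p$, or $p$ slides through $N^*$ and is a top piece of $Z'$. In the first case cancellation shows that $N'$ is a solution with smaller $\ell$. So the second case holds, and we cancel $p$. At the end $N\cong Z'\cdot N^*$, and comparing $\ell$ shows that $Z'$ is a product.
\end{proof}

The rest of the proof is in the spirit of Bonahon's analysis of cobordisms of surface automorphisms \cite{Bo}. Call an annulus in $N$ \emph{vertical} if it joins the two faces. Let the \emph{window} of $N$ be a neighborhood of the suture, of the characteristic $I$-bundles with $\chi<0$, and of the vertical frontier annuli of the characteristic submanifold. It is a product region by Lemma~\ref{lem:free}(a). Let $B$ be its complement.

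Atoms slide through the window. So do annular pieces. Otherwise the curve of such a piece would be one of the finitely many disjoint curves on the characteristic solid tori in $B$. These curves are carried along by all slides, which contradicts Lemma~\ref{lem:noback}(b). By Claim~\ref{c:slide}, $t$ therefore induces a homeomorphism $\psi$ of $B$. Moreover, $X_0$ and $X_1$ are obtained from one and the same manifold by attaching the mapping tori of $\psi$ on the top and on the bottom of $B$, respectively.

Fix a component $B_0$ of $B$, and replace $\psi$ by its first return map to $B_0$. Let $E_i\subset X_i$ be the mapping tori of the two faces of $B_0$.

\begin{claim}\label{c:periodic}
Both $E_0$ and $E_1$ are connected, and $\psi$ is isotopic to a periodic map on $\partial B_0$.
\end{claim}

\begin{proof}
The group $H_1(N;\Q)$ maps $t$-equivariantly onto the homology of the graph dual to the frontier annuli. As $t-1$ is invertible, the quotient of this graph by $t$ is a tree. If there are $e$ orbits of vertical annuli, the complementary regions thus form $e+1$ orbits. The corresponding $e$ tori cut $X_i$ into at most $e+1$ components. So $E_i$ is connected.

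Since $S^3$ contains no Klein bottle, no power of $\psi$ reverses a curve in a face. If $B_0$ is a solid torus, $\psi$ therefore preserves both the meridian and the oriented class of the sutures, and it is periodic on $\partial B_0$.

Otherwise, consider a frontier annulus with both ends on the same face. Its orbit splits $N$ into two parts, one of which misses the other face. By tautness that part consists of solid tori. So the annulus lies on a characteristic solid torus that meets only one face and gives a leaf of the tree. The stabilizer of this torus is transitive on its frontier annuli. As no curve is reversed, it is also transitive on the annuli in which the torus meets the face.

By Johannson's finiteness theorem \cite{Jo}, a power of $\psi$ is a product of twists along frontier annuli. On $\partial B_0$ this is a product of Dehn twists whose exponents sum to zero over each of these solid tori. By transitivity the exponents on each torus are equal, so they vanish.
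\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Claim~\ref{c:periodic}, $E_0\cup-E_1$ is Seifert fibered with Euler number zero, and $E_0,E_1$ are connected unions of fibers with the same boundary. By tautness, the two faces of $B_0$ have the same Euler characteristic. Hence so do the base orbifolds of $E_0$ and $E_1$.

Each $E_i$ is bounded by incompressible tori in a knot exterior. So it is $T^2\times I$, a torus knot exterior, a cable space or a composing space \cite[Lemma VI.3.4]{JS}. The number of boundary tori and the orbifold Euler characteristic determine the base; here we use that $1/p+1/q$ determines a coprime pair $\{p,q\}$. The Euler numbers of $E_0$ and $E_1$ relative to a common section over the boundary are equal. As the cone orders are coprime, the Seifert invariants agree. So $E_0\cong E_1$ by an orientation-preserving homeomorphism rel boundary.

Doing this for every orbit of components of $B$ gives an orientation-preserving homeomorphism $X_0\to X_1$ that preserves the meridian and the longitude. Hence $K_0$ and $K_1$ are isotopic.
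\end{proof}

\end{document}
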